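\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Profile Decomposition and Scattering for Cubic NLS]{Nonlinear Profile Decomposition and Scattering down to the Critical Regularity for the 3D Cubic NLS Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We split rough solutions of the defocusing cubic Schr\"odinger equation on $\R^3$, for all time, into a profile of finite energy, a free wave and a small error. This yields global well-posedness and scattering for all data in $H^s(\R^3)$ with $s>1/2$, and for all radial data at the critical regularity $H^{1/2}(\R^3)$.
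\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for the defocusing cubic nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
\left\{\begin{array}{ll}
i\partial_tu+\Delta u=f(u):=|u|^2u, & x\in\R^3,\ t\in\R,\\
u(0,x)=u_0(x).
\end{array}\right.
\end{equation}
The set of solutions is preserved by the dilations
\begin{equation}\label{scaling}
u^\lambda(t,x)=\lambda u(\lambda^2t,\lambda x),\qquad \|u^\lambda(0)\|_{\dot H^s}=\lambda^{s-1/2}\|u_0\|_{\dot H^s},
\end{equation}
so the critical Sobolev exponent is $s=1/2$. The flow conserves
\begin{equation*}
\text{(Mass)}\quad \int|u|^2dx,\qquad\qquad
\text{(Energy)}\quad \mathcal E[u]:=\int\Big(\frac12|\nabla u|^2+\frac14|u|^4\Big)dx,
\end{equation*}
and neither quantity lies at the critical regularity.

The problem is locally well-posed in $H^s$ for $s\ge1/2$ by Cazenave and Weissler \cite{CW}, and ill-posed for $s<1/2$ by Christ, Colliander and Tao \cite{CCT}. Ginibre and Velo \cite{GV} proved that $H^1$ solutions scatter. It is conjectured that solutions are global and scatter in the whole range $s\geq 1/2$.

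Bourgain \cite{B} was the first to go below the energy space, with global existence for $s>11/13$. Colliander, Keel, Staffilani, Takaoka and Tao reached $s>5/6$ with the $I$-method \cite{CKSTT1}, and then $s>4/5$, together with scattering, by means of the interaction Morawetz inequality \cite{CKSTT2}. Dodson \cite{D1} lowered the exponent to $5/7$ and Su \cite{Su} to $2/3$; Su also obtained global existence for $s>49/74$. For radial data, Dodson \cite{D2} proved the conjecture for every $s>1/2$. At $s=1/2$, Kenig and Merle \cite{KM} proved scattering under the assumption that the $\dot H^{1/2}$ norm stays bounded. The unconditional critical results known to us ask for more integrability of the data, as in \cite{D4}. For the radial cubic wave equation the corresponding assumption was removed in \cite{D3}.

Our first two theorems resemble the nonlinear profile decomposition, which originates in work of Bahouri and G\'erard \cite{BG}, Merle and Vega \cite{MV} and Keraani \cite{Ke}. Farah and Pigott \cite[Theorem 1.3]{FP} established it for the supercritical generalized KdV equations, whose critical norm also lies between mass and energy. They write a solution as a sum of nonlinear profiles, a free remainder and an error, and they use Kato smoothing to show that the remainder hardly interacts with the profiles. Such a decomposition holds on intervals where the profiles have bounded space-time norms, and the remainder must be very small in terms of those norms.

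We prove two decompositions of this shape with a single profile. The decoupling again comes from smoothing, but the smoothing estimates rest on the energy of the profile. Its space-time norms may exceed any power of the inverse size of the remainder. Both statements concern $H^1$ solutions, which are global, and the bounds do not involve the $H^1$ norm. The Littlewood--Paley projections are defined in Section \ref{notation}.

\begin{theorem}[Radial Profile Decomposition]\label{radial}
For every sufficiently small $\eps>0$ there is $L_0$ with the following property. Let $L\ge L_0$, let $u_0\in H^1(\R^3)$ be radial, put $R=P_{>L}u_0$, and assume
\begin{equation}\label{hypR}
\|u_0\|_{L^2}\le e^{L^{11/10}},\quad \|R\|_{\dot H^{1/2}}\le\eps^2,\quad
\mathcal E[P_{\le L}u_0]+L^{4/3}\|R\|_{\dot H^{1/3}}^2\le L^{-1/15}.
\end{equation}
Then the solution of \eqref{nls} can be written on $\R\times\R^3$ as
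\begin{equation}\label{decomp}
u=U+e^{it\Delta}R+\rho,
\end{equation}
where $\sup_t\mathcal E[U(t)]\le L^{-1/20}$ and $\|\rho\|_{L^\infty_t\dot H^{1/2}_x\cap L^5_{t,x}}\lesssim\eps^3$. Moreover, $\|u\|_{L^5_{t,x}}\le C(L)$.
\end{theorem}

\begin{theorem}[Profile Decomposition without Symmetry]\label{general}
Let $1/2<s<1$. There are $c_0>0$ and $L_0$ with the following property. Let $L\ge L_0$ be dyadic and let $u_0\in H^1(\R^3)$ satisfy
\begin{equation}\label{hypG}
\|u_0\|_{L^2}\le e^{c_0\log^2L},\quad \mathcal E[P_{\le L}u_0]\le\tfrac12,\quad
\|P_Nu_0\|_{L^2}\le\tfrac12L^{s-1}N^{-s}\ \ (N>L).
\end{equation}
Then \eqref{decomp} holds on $\R\times\R^3$ with $R=P_{>L}u_0$, $\sup_t\mathcal E[U(t)]\le1$ and $\|\rho\|_{L^\infty_t\dot H^{1/2}_x\cap L^5_{t,x}}\lesssim L^{-1}$. Moreover, $\|u\|_{L^5_{t,x}}\le C(s,L)$.
\end{theorem}

Their application is our main result.

\begin{theorem}\label{main}
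Assume one of the following:
\begin{itemize}
\item[$(i)$] $s=1/2$ and $u_0\in H^{1/2}(\R^3)$ is radial;
\item[$(ii)$] $s>1/2$ and $u_0\in H^s(\R^3)$.
\end{itemize}
Then the solution of \eqref{nls} is global and belongs to $L^5(\R\times\R^3)$, and there are $u_\pm\in H^s(\R^3)$ such that
\begin{equation*}
\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}u_\pm\|_{H^s}=0.
\end{equation*}
In case $(ii)$, $\|u\|_{L^5_{t,x}}$ is bounded in terms of $s$ and $\|u_0\|_{H^s}$.
\end{theorem}

\begin{remark}
Theorem \ref{main} proves the conjecture in full for radial data, and up to the endpoint for general data. We do not treat nonradial data at $s=1/2$, nor data in $\dot H^{1/2}$ of infinite mass.
\end{remark}

Part $(i)$ depends on the exponent $11/10$ in \eqref{hypR} being larger than one. A function in $H^{1/2}$ has arbitrarily large frequencies $N$ below which its energy is $O(N/\log N)$. This separates the remainder from the profile by a frequency ratio $L$ of at most about $\log N$, while the Morawetz inequalities bound the profile only by a power of $N$. The profile must therefore be exponentially small, with a rate better than $e^{-L}$, where it could resonate with the remainder. To show this we decompose in the frequency dual to \emph{time}. A free wave of spatial frequency $L$ has time frequency $L^2$. Once the incoming radiation has been removed, the profile is Gevrey regular in time, with tail $e^{-c|\omega|^{5/9}}$ at time frequency $\omega$. Since $5/9>1/2$, this suffices.

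For part $(ii)$ we use that the energy of the low frequencies moves slowly. The amount of it on one side of a plane then serves as a Morawetz weight for the high frequencies.

Several ingredients are borrowed. The frequency splitting and the almost conserved energy come from \cite{B,CKSTT1,CKSTT2}. Long-time estimates proved by induction on the frequency, and their combination with radial local smoothing, are due to Dodson \cite{D2}. Bilinear estimates obtained by integrating conservation laws over planes appear in Planchon and Vega \cite{PV}, and Ifrim and Tataru \cite{IT} use estimates of this kind in a global bootstrap argument.

\subsection{Organization}
Section \ref{notation} fixes the notation. Section \ref{review} collects the facts we need about the Cauchy problem, together with the radial smoothing estimates. Theorems \ref{radial} and \ref{general} are proved in Sections \ref{secradial} and \ref{secgeneral}, which are independent of each other. Theorem \ref{main} is deduced in Section \ref{secscat}.

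\section{Notation}\label{notation}

We write $a\lesssim b$ for $a\le Cb$, and $\jb a=(1+|a|^2)^{1/2}$. Implicit constants never depend on $L$ or $\eps$. Fix a smooth even function $q:\R\to[0,1]$ with $q=1$ on $[-1,1]$ and $q=0$ outside $(-2,2)$. Put
\[
P_{\le N}=q(-\Delta/N^2),\qquad P_{>N}=1-P_{\le N},\qquad P_N=P_{\le N}-P_{\le N/2},
\]
and write $u_{\le N}$, $u_{>N}$, $u_N$ for the corresponding pieces of $u$. In $P_N$ the number $N$ is always dyadic.

The Fourier transform in $x$ is denoted by $\mathcal F$. A hat denotes the Fourier transform in time, $\widehat w(\omega)=\int e^{i\omega t}w(t)dt$, and the support of $\widehat w$ in $\omega$ is the \emph{time spectrum} of $w$. The operator $\mu(D_t)$ multiplies $\widehat w$ by $\mu(\omega)$. Thus $\mu(D_t)e^{it\Delta}\phi=e^{it\Delta}\mu(-\Delta)\phi$. We set
\[
GF(t)=-i\int_{-\infty}^te^{i(t-t')\Delta}F(t')dt'.
\]

If $w$ is radial and $r=|x|$, then $w(r)$ denotes the function $t\mapsto w(t,r)$. We use the Banach spaces of radial functions with norms
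\[
\|w\|_X=\Big\|\sup_{r>0}\ \max(1,r|\omega|^{1/2})\,|\widehat w(\omega,r)|\Big\|_{L^2_\omega},\qquad
\|F\|_Y=\int_0^\infty\|F(r)\|_{L^2_t}\,r\,dr.
\]
If $\mu$ is bounded, then $\mu(D_t)$ is bounded on both.

\section{Review of the Well-Posedness Theory and Smoothing Estimates}\label{review}

We use the Strichartz estimates, including the endpoint \cite{KT}, without comment. The next two theorems are standard; see \cite{CW,C,T} for the first and \cite{GV,LS,CKSTT2,T} for the second.

\begin{theorem}[Local Theory]\label{local}
Let $s\ge1/2$ and $u_0\in H^s$. There is a unique maximal solution $u\in C(I;H^s)$ of \eqref{nls} that lies in $L^5_{t,x}$ on compact subintervals of $I$. On each such subinterval, the solution depends continuously in $L^5_{t,x}$ on the datum in $H^{1/2}$. If $u\in L^5(I\times\R^3)$, then $I=\R$ and $u$ scatters in $H^s$ in both time directions.
\end{theorem}

\begin{theorem}[Finite Energy Theory]\label{H1}
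If $u_0\in H^1$, the solution is global, and $u_0\mapsto u$ is continuous from $H^1$ to $L^\infty(\R;H^1)\cap L^2(\R;W^{1,6})$. On every interval $I$,
\begin{equation}\label{morawetz}
\int_I\int_{\R^3}\Big(1+\frac1{|x|}\Big)|u|^4dxdt\lesssim(1+\|u_0\|_{L^2}^2)\|u\|^2_{L^\infty_I\dot H^{1/2}}.
\end{equation}
\end{theorem}

Next we record the radial form of Kato's smoothing effect \cite{Ka}, with its short proof.

\begin{lemma}\label{linear}
For radial $\phi$ and $F$,
\[
\|e^{it\Delta}\phi\|_X\lesssim\|\phi\|_{\dot H^{1/2}},\qquad
\|GF\|_X+\|GF\|_{L^\infty_t\dot H^{1/2}}+\Big\|\int e^{-it\Delta}F(t)dt\Big\|_{\dot H^{1/2}}\lesssim\|F\|_Y.
\]
\end{lemma}

\begin{proof}
Let $k=\sqrt\omega$, with $k\geq0$ for $\omega\geq0$ and $\Im k>0$ for $\omega<0$. The time Fourier transform of $e^{it\Delta}\phi$ is a constant multiple of $1_{\omega>0}\,r^{-1}\sin(kr)\mathcal F\phi(k)$. This gives the first estimate, and also $\sup_rr\|e^{it\Delta}\phi(r)\|_{L^2_t}\lesssim\|\phi\|_{\dot H^{-1/2}}$. By duality, the latter gives the two bounds in $\dot H^{1/2}$. Averaging the kernel $e^{ik|x-y|}/(4\pi|x-y|)$ over spheres, we find
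\begin{equation}\label{kernel}
\widehat{GF}(\omega,r)=-\frac1r\int_0^\infty g(\omega,r,r')\widehat F(\omega,r')\,r'dr',\qquad
g=\frac12\int_{|r-r'|}^{r+r'}e^{ik\ell}d\ell.
\end{equation}
Since $|g|\le\min(r,|k|^{-1})$, the bound in $X$ follows from Minkowski's inequality.
\end{proof}

\begin{lemma}\label{embed}
Let $2\le a,p<\infty$ and $\alpha\ge0$ be such that $\beta:=1-2/a+2\alpha\in(0,1)$. Then
\begin{equation}\label{emb}
\Big(\int_0^\infty\big(r^\beta\|w(r)\|_{L^a_t}\big)^p\frac{dr}r\Big)^{1/p}\lesssim\big\||D_t|^{-\alpha}w\big\|_X.
\end{equation}
In particular,
\begin{equation}\label{tri}
\|w\|_{L^5_{t,x}}\lesssim\|w\|_X,\qquad \|w_1w_2w_3\|_Y\lesssim\|w_1\|_X\|w_2\|_X\|w_3\|_X.
\end{equation}
If the time spectrum of $w$ lies in $|\omega|\ge K^2$, then
\begin{equation}\label{pot}
\|w(r)\|_{L^2_t}\lesssim\jb{Kr}^{-1}\|w\|_X,\qquad \|r^{-4/3}w\|_Y\lesssim K^{-2/3}\|w\|_X.
\end{equation}
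\end{lemma}

\begin{proof}
Let $h_j$ be the contribution of $4^j\le|\omega|<4^{j+1}$ to the right side of \eqref{emb}. The inequalities of Hausdorff--Young and H\"older give
\[
r^\beta\|w(r)\|_{L^a_t}\lesssim\sum_j\min\big((2^jr)^\beta,(2^jr)^{\beta-1}\big)h_j,
\]
and \eqref{emb} follows from Young's inequality and $\ell^2\subset\ell^p$. For \eqref{tri} take $\alpha=0$ and $(a,p)=(5,5)$ or $(6,3)$. The first bound in \eqref{pot} is Plancherel's theorem, and the second follows by integration in $r$.
\end{proof}

\begin{remark}\label{qual}
Let $u$ be a radial $H^1$ solution. Theorem \ref{H1} gives $f(u)\in L^1_tH^1_x$, so that
\begin{equation}\label{duhamel}
u=e^{it\Delta}u_-+Gf(u)\qquad\text{for some }u_-\in H^1.
\end{equation}
Apply Minkowski's inequality to \eqref{duhamel} in the norm $w\mapsto\||w|^3\|_Y^{1/3}$, and use \eqref{tri} for free waves. This shows that $f(u)\in Y$, and hence $u\in X$. The same argument for differences shows that $u\in X$ depends continuously on $u_0\in H^1$.
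\end{remark}

Finally, for $T\ge1$ and $\tau\in\R$ we define the localized norms
\[
\|h\|_{T,\tau}=\big\|\jb{(t-\tau)/T}^{-1}h\big\|_{L^2_t},\qquad \|h\|_{\infty,\tau}=\|h\|_{L^2_t}.
\]
They increase with $T$. Cutting $\R$ into intervals of length $T'\le T$ gives
\begin{equation}\label{subadd}
\sup_\tau\|h\|_{T,\tau}\lesssim(T/T')^{1/2}\sup_\tau\|h\|_{T',\tau}.
\end{equation}
Moreover,
\begin{equation}\label{mult}
\|\mu(D_t)h\|_{T,\tau}\lesssim\big(\|\mu\|_{L^\infty}+T^{-1}\|\mu'\|_{L^\infty}\big)\|h\|_{T,\tau}.
\end{equation}
Indeed, the square of the dual norm is $\|h\|_{L^2}^2+T^{-2}\|(t-\tau)h\|^2_{L^2}$, and the commutator of $t$ with $\mu(D_t)$ is a unimodular multiple of $\mu'(D_t)$.

\section{Nonlinear Profile Decomposition: Radial Data}\label{secradial}

For $0<\theta\le1$ let $Q_\theta=q(D_t/(\theta L^2))$, and let $Q=Q_1$. For an integer $n\ge1$, let $\Pi_n$ be the time multiplier with symbol
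\[
\pi_n(\omega)=1-q\big((|\omega|-n+1)_+\big).
\]
This symbol vanishes for $|\omega|\le n$ and equals $1$ for $|\omega|\ge n+1$. We also put
\[
\Lambda=\jb{D_t/L^2}^{-1/12},\qquad \delta=L^{-1/40},\qquad M=e^{L^{11/10}}.
\]

\begin{proof}[Proof of Theorem \ref{radial}]
Throughout, $L$ is large in terms of $\eps$. Define the profile by $U=Qu$, and let $W=u-U$. We show that the bounds
\begin{equation}\label{boot}
\sup_t\mathcal E[U(t)]\le\delta^2,\qquad \|W\|_X+\|W\|_{L^\infty_t\dot H^{1/2}}\le\eps,\qquad \|\Lambda W\|_X\le\delta L^{-1/2}
\end{equation}
imply the same bounds with the right sides halved. The data $\lambda u_0$, $0\le\lambda\le1$, all satisfy \eqref{hypR}, and the left sides of \eqref{boot} are continuous in $\lambda$ by Theorem \ref{H1} and Remark \ref{qual}. It will follow that \eqref{boot} holds. The other assertions of the theorem are obtained along the way, in \eqref{budget} and \eqref{rho}.

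\smallskip
\noindent\textbf{Step 1.} We draw the first consequences of \eqref{boot}. Integrating $\partial_r|U|^3$ from infinity gives $r^2|U|^3\lesssim\|U\|_{L^4}^2\|\nabla U\|_{L^2}$, that is,
\begin{equation}\label{point}
|U(t,r)|\lesssim\delta^{2/3}r^{-2/3}.
\end{equation}
Let $F_1=f(u)-f(U)$. We can write $F_1=F'+F''$ with $|F'|\lesssim|U|^2|W|$ and $|F''|\lesssim|W|^3$. By Lemma \ref{embed}, $\|F'\|_Y\lesssim\delta^{4/3}L^{-2/3}$ and $\|F''\|_Y\lesssim\eps^3$. The embedding $L^{12/7}_t\subset\dot H^{-1/12}_t$, and \eqref{emb} with $(a,\alpha)=(6,0)$ and $(4,1/12)$, give
\[
\|\Lambda F''\|_Y\lesssim L^{1/6}\int_0^\infty\|W(r)\|_{L^6_t}^2\|W(r)\|_{L^4_t}\,r\,dr\lesssim\|W\|_X^2\|\Lambda W\|_X.
\]
Therefore
\begin{equation}\label{F1}
\|F_1\|_Y\lesssim\eps^3,\qquad \|QF_1\|_Y\lesssim\|\Lambda F_1\|_Y\lesssim\eps^2\delta L^{-1/2}.
\end{equation}
Applying $Q$ to \eqref{duhamel}, and then letting $t\to-\infty$, we obtain
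\begin{equation}\label{Ueq}
U=e^{it\Delta}P_{\le L}u_-+GQf(U)+GQF_1,\qquad \|\nabla P_{\le L}u_-\|_{L^2}\lesssim\delta.
\end{equation}

Conservation of mass and \eqref{boot} give $\|u\|_{L^\infty_t\dot H^{1/2}}\lesssim M$. Since $Q$ is a convolution in time, \eqref{morawetz} implies $\int_0^\infty(r+r^2)\|U(r)\|_{L^4_t}^4dr\lesssim M^4$. By \eqref{point} and the Cauchy--Schwarz inequality,
\[
\|f(U)\|_Y\lesssim\int_0^\infty r^{1/3}\|U(r)\|_{L^4_t}^2dr\lesssim M^2.
\]
Hence \eqref{duhamel} yields
\begin{equation}\label{budget}
\|u\|_{L^5_{t,x}}\lesssim\|u\|_X\lesssim M^2.
\end{equation}

We need two bounds that do not involve $M$:
\begin{equation}\label{caps}
\|\Pi_1u\|_{L^\infty_tL^2_x}\lesssim\eps,\qquad \sup_{r,\tau}\|U(r)\|_{1,\tau}\lesssim\delta.
\end{equation}
For the first, \eqref{boot} gives $\|P_{>1}u(t)\|_{L^2}\lesssim\eps$ and
\[
\|\partial_tP_{\le1}u(t)\|_{L^2}\lesssim\|\Delta P_{\le1}u\|_{L^2}+\|U\|_{L^6}^3+\|W\|_{L^3}^3\lesssim\eps.
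\]
Thus $\|u(t)-u(t')\|_{L^2}\lesssim\eps\jb{t-t'}$. This suffices, because $\Pi_1=1-q(D_t)$ and $q(D_t)$ has a Schwartz kernel of integral one.

For the second, write $U=U'+G(1_{t>\tau}QF_1)$ on $[\tau,\tau+1]$. The last term is $O(\delta)$ in $L^\infty_rL^2_t$ by \eqref{F1} and Lemma \ref{linear}. The function $U'$ has datum $U(\tau)$ and source $Qf(U)$, and $\|\nabla Qf(U)\|_{L^\infty_tL^{6/5}_x}\lesssim\delta^3$. So $\nabla U'$ is $O(\delta)$ in $L^\infty_tL^2_x\cap L^2_tL^6_x$ on this interval. By Sobolev embedding, $U'$ is $O(\delta)$ in $L^2_tL^\infty_x$ there. This proves \eqref{caps}.

\smallskip
\noindent\textbf{Step 2.} We remove the incoming radiation from the profile. Let
\[
\Phi=\Pi_1\big(e^{it\Delta}P_{\le L}u_-+GQF_1\big).
\]
By \eqref{F1} and \eqref{Ueq}, $\|\Phi\|_X\lesssim\delta$. Consider the equation
\begin{equation}\label{weq}
w=\Phi+G\Pi_1Q\big(f(U)-f(U-w)\big)
\end{equation}
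in the subspace of $X$ of functions with time spectrum in $1\le|\omega|\le2L^2$. In this subspace, \eqref{point} and Lemma \ref{embed} give
\[
\|f(U-w)-f(U-w')\|_Y\lesssim\big(\delta^{4/3}+\|w\|_X^2+\|w'\|_X^2\big)\|w-w'\|_X.
\]
By the contraction principle, \eqref{weq} has a solution with $\|w\|_X\lesssim\delta$. Set $v=U-w$. Then $\|v\|_X\lesssim M^2$. Subtracting \eqref{weq} from \eqref{Ueq}, we find
\begin{equation}\label{veq}
\Pi_nv=G\Pi_nQf(v)\qquad\text{for all }n\ge2.
\end{equation}

The next lemma is the main point. In it, $\sigma(r)=r^{-99/100}$ for $r\le1$ and $\sigma(r)=r^{-2/3}$ for $r\ge1$.

\begin{lemma}\label{gevrey}
There is $\eta>0$, independent of $L\geq1$, with the following property. Let $v\in X$ satisfy \eqref{veq} and, for all $t,\tau\in\R$ and $r>0$,
\begin{itemize}
\item[$(i)$] $|v(t,r)|\le\eta\sigma(r)$ and $\|v(r)\|_{1,\tau}\le\eta$;
\item[$(ii)$] $|\Pi_1v(t,r)|\le r^{-1}$;
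\item[$(iii)$] $\int_S^{2S}\|\Pi_1v(r)\|_{T,\tau}^2\,r^2dr\le T$ whenever $1\le S\le T$.
\end{itemize}
Then $\|\Pi_nv(r)\|_{L^2_t}\lesssim\jb r^{-1}\exp(-\frac12n^{5/9})\|v\|_X$ for all $n\ge1$ and $r>0$.
\end{lemma}

Its proof is given at the end of the section. Let us check the hypotheses. The Cauchy--Schwarz inequality in $\omega$ gives
\[
|w|+|\Pi_1w|\lesssim\delta\min\big(L,r^{-1}\sqrt{\log L}\big)\le\delta L^{1/100}\sqrt{\log L}\ \sigma(r).
\]
Together with \eqref{point}, \eqref{caps} and \eqref{pot}, this proves $(i)$ for large $L$. By \eqref{boot} and \eqref{caps}, $\|\Pi_1U\|_{L^\infty_tH^1_x}\lesssim\eps$. So $(ii)$ follows, for small $\eps$, from the radial inequality $r|h(r)|\lesssim\|h\|_{H^1}$ and the last display. In $(iii)$, $\Pi_1U$ contributes $O(\eps^2T)$, and $\Pi_1w$ contributes $O(\delta^2S)$ by \eqref{pot}.

Let $1/100\le\theta\le1$. The operator $1-Q_\theta$ annihilates $f(Q_{\theta/8}U)$, and $Q_{\theta/8}U$ also satisfies \eqref{point}. Using \eqref{pot} for $w$ and Lemma \ref{gevrey} with $n\sim L^2$ for $v$, we get
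\begin{equation}\label{highF}
\begin{aligned}
\|(1-Q_\theta)f(U)\|_Y&\lesssim\delta^{4/3}\big\|r^{-4/3}(1-Q_{\theta/8})(w+v)\big\|_Y\\
&\lesssim\delta^{4/3}\big(\delta L^{-2/3}+M^2e^{-cL^{10/9}}\big)\lesssim\delta^2L^{-2/3}.
\end{aligned}
\end{equation}
Here we used $10/9>11/10$. Inserting \eqref{highF} and \eqref{F1} into \eqref{Ueq} gives $\|(1-Q_\theta)U\|_X\lesssim\delta L^{-1/2}$. Hence
\begin{equation}\label{highu}
\|\Lambda(1-Q_\theta)u\|_X\lesssim\delta L^{-1/2}.
\end{equation}

\smallskip
\noindent\textbf{Step 3.} We compare $U(0)$ with $P_{\le L}u_0$, and then estimate $W$. Let $\kappa$ be the kernel of $Q$. By Duhamel's formula, $U(0)-P_{\le L}u_0=\mathcal Tf(u)$, where
\[
\mathcal TF=-i\int\kappa(t)\int_0^te^{i(t-t')\Delta}F(t')dt'dt.
\]
The kernel $\kappa$ has width $L^{-2}$, and $f(U)$ and $\nabla f(U)$ are $O(\delta^3)$ in $L^\infty_tL^2_x$ and $L^\infty_tL^{6/5}_x$ respectively. Thus $\|\mathcal Tf(U)\|_{\dot H^\nu}\lesssim\delta^3L^{\nu-2}$ for $0\le\nu\le1$. For the other term we use
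\[
\mathcal F(\mathcal TF_1)(\xi)=\frac1{2\pi}\int m(\omega,\xi)\,\mathcal F\widehat{F_1}(\omega,\xi)d\omega,\qquad
m=\frac{q(\omega/L^2)-q(|\xi|^2/L^2)}{\omega-|\xi|^2}.
\]
If $|\xi|\le2L$, then $|m|\lesssim(L^2+|\omega|)^{-1}$. Otherwise $|m|\lesssim|\xi|^{-2}1_{|\omega|\le2L^2}$. For radial $h$ we have $|\mathcal Fh(\xi)|\lesssim|\xi|^{-1}\int_0^\infty|h|\,r\,dr$. So the Cauchy--Schwarz inequality gives
\[
|\mathcal F(\mathcal TF_1)(\xi)|\lesssim\frac L{|\xi|(L^2+|\xi|^2)}\|\Lambda F_1\|_Y.
\]
With \eqref{F1}, we conclude that
\begin{equation}\label{init}
\|U(0)-P_{\le L}u_0\|_{\dot H^\nu}\lesssim\eps^2\delta L^{\nu-1},\qquad0\le\nu\le1.
\end{equation}

Let $\rho=W-e^{it\Delta}R$ and $F_2=(1-Q)f(u)$. Then $\rho(0)=P_{\le L}u_0-U(0)$ and
\[
\rho=e^{it\Delta}\rho(0)+GF_2+i\int e^{i(t-t')\Delta}1_{t'<0}F_2(t')dt'.
\]
The integral operator in the last term commutes with $\Lambda$. Multiplication by $1_{t<0}$ is bounded on $H^{-1/12}(\R)$, so $\|\Lambda(1_{t<0}F_2)\|_Y\lesssim\|\Lambda F_2\|_Y$ by scaling. Lemma \ref{linear}, \eqref{F1}, \eqref{highF} and \eqref{init} now yield
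\begin{equation}\label{rho}
\|\rho\|_X+\|\rho\|_{L^\infty_t\dot H^{1/2}}\lesssim\eps^3,\qquad\|\Lambda\rho\|_X\lesssim\eps^2\delta L^{-1/2}.
\end{equation}
By \eqref{hypR}, the free wave $e^{it\Delta}R$ is $O(\eps^2)$ in $X\cap L^\infty_t\dot H^{1/2}$, and
\[
\|\Lambda e^{it\Delta}R\|_X\lesssim L^{1/6}\|R\|_{\dot H^{1/3}}\le L^{-1/30}L^{-1/2}.
\]
This improves the last two bounds in \eqref{boot}.

\smallskip
\noindent\textbf{Step 4.} It remains to estimate the energy. Since $i\partial_tU+\Delta U=Qf(u)$, we have $\frac d{dt}\mathcal E[U]=\mathcal M(u,u,u,u)$, where
\[
\mathcal M(h_1,h_2,h_3,h_4)=\Re\int\overline{\partial_tQh_1}\,\big(Qh_2\,\overline{Qh_3}\,Qh_4-Q(h_2\overline{h_3}h_4)\big)dx.
\]
This form is a superposition of integrals of products of time translates of its arguments, with respect to a measure of total variation $O(L^2)$. Write $u=a+b+c$ with $a=Q_{1/100}u$ and $c=(1-Q_{1/8})u$. The form vanishes when all four arguments equal $a+b$. So we need only consider terms containing $c$.

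A term with one $c$ and three $a$'s is a function of time with spectrum in $|\omega|\ge L^2/20$. By \eqref{boot} and \eqref{caps}, it is bounded by $CL^2\|a\|_{L^\infty_tL^6_x}^3\|c\|_{L^\infty_tL^2_x}\lesssim L^2\delta^3$. On this spectrum $\partial_t^{-1}$ acts as convolution with a kernel of $L^1$ norm $O(L^{-2})$. Hence the integral of such a term over any interval is $O(\delta^3)$.

Every other term has at least two arguments $h\in\{b,c\}$. These have time spectrum in $|\omega|\ge L^2/100$. We use \eqref{highu}, and \eqref{emb} with $\alpha=5/12$ and with $\alpha=1/8$, to obtain
\[
\|r^{-2/3}h\|_{L^2_{t,x}}\lesssim L^{-5/6}\|\Lambda h\|_X\lesssim\delta L^{-4/3},\qquad
\|h\|_{L^4_{t,x}}\lesssim L^{-1/4}\|\Lambda h\|_X\lesssim\delta L^{-3/4}.
\]
The function $a=Q_{1/100}U$ satisfies \eqref{point}. Group the four factors into two pairs, each containing $b$ or $c$. The $L^1_t$ norm of the term is then at most
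\[
CL^2\big(\delta^{5/3}L^{-4/3}+\delta^2L^{-3/2}\big)^2\lesssim\delta^3.
\]
Together with \eqref{hypR} and \eqref{init}, this gives
\[
\sup_t\mathcal E[U(t)]\le\mathcal E[U(0)]+C\delta^3\lesssim L^{-1/15}+\eps^4\delta^2+\delta^3.
\]
For small $\eps$ and large $L$, the first bound in \eqref{boot} is improved as well.
\end{proof}

We still owe the proof of the lemma.

\begin{proof}[Proof of Lemma \ref{gevrey}]
Let $\gamma=5/9$, $\Theta_n=\exp(n^\gamma)$ and $v_n=\Pi_nv$. We prove by induction on $n\ge1$ that, for all $r$ and $\tau$,
\begin{align}
\jb r\|v_n(r)\|_{T,\tau}&\le(T/\Theta_n)^{1/4}\qquad\text{if }\max(1,r)\le T\le\Theta_n,\label{ind1}\\
\jb r\|v_n(r)\|_{L^2_t}&\le B\Theta_n^{-1/2}.\label{ind2}
\end{align}
For $n\le7$, \eqref{ind1} follows from $(i)$ and \eqref{mult} if $\eta$ is small. Also \eqref{ind2} follows from \eqref{pot}, with $B$ a fixed multiple of $\|v\|_X$. Let $n\ge8$, and assume both bounds for all smaller indices. The implicit constants below do not depend on $n$ or $\eta$.

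\smallskip
\noindent\emph{Pointwise bounds.} Put $v^{(0)}=v-v_1$ and $v^{(m)}=v_m-v_{m+1}$. The time spectrum of $v^{(m)}$ lies in $m\le|\omega|\le m+2$, and $v^{(m)}$ is the convolution of $v$ with a kernel bounded in $L^1$ uniformly in $m$. Thus $|v^{(m)}|\lesssim\eta\sigma$.

Let $2\le m\le n-2$. Because of its spectrum, $|v^{(m)}(\tau,r)|\lesssim\|v^{(m)}(r)\|_{1,\tau}$. If $r\le\Theta_m$, then \eqref{ind1} with $T=\max(1,r)$ gives $|v^{(m)}|\lesssim\jb r^{-3/4}\Theta_m^{-1/4}$. If $r>\Theta_m$, the same bound follows from $(ii)$, since $v^{(m)}=(\Pi_m-\Pi_{m+1})v_1$. Consequently
\begin{equation}\label{sup}
|v^{(m)}|\lesssim\min(\eta,\Theta_m^{-1/4})\,\sigma\le\eta^{1/25}\Theta_m^{-6/25}\sigma,\qquad0\le m\le n-2.
\end{equation}

\noindent\emph{Integrated bounds.} For $1\le T\le\infty$ define
\[
A_T[h]=\sup_\tau\int_0^\infty\sigma(r)^2\|h(r)\|_{\max(T,r),\tau}\,r\,dr.
\]
We claim that for $1\le m\le n-1$,
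\begin{equation}\label{AT}
A_T[v_m]\lesssim(T/\Theta_m)^{1/4}+(T/\Theta_m)^{1/2}\quad(T<\infty),\qquad A_\infty[v_m]\lesssim B\Theta_m^{-1/2}.
\end{equation}
Note that $\int_0^\infty\sigma^2\jb r^{-3/4}r\,dr<\infty$. The second bound therefore follows from \eqref{ind2}. For the first, \eqref{ind1} and \eqref{subadd} give, when $r\le\Theta_m$,
\[
\jb r\|v_m(r)\|_{\max(T,r),\tau}\lesssim\jb r^{1/4}(T/\Theta_m)^{1/4}+(T/\Theta_m)^{1/2},
\]
which takes care of that range of $r$. On a shell $S\le r\le2S$ with $S\ge\Theta_m$, we use $(iii)$, \eqref{mult} and the Cauchy--Schwarz inequality. The shell contributes at most $CS^{-5/6}\max(T,S)^{1/2}$. The sum over $S=2^j\Theta_m$, $j\geq0$, is $O(\Theta_m^{-5/6}T^{1/2}+\Theta_m^{-1/3})$. This proves \eqref{AT}.

Let $d_T=(T/\Theta_n)^{1/4}$ for $1\leq T\le\Theta_n$, and let $d_\infty=B\Theta_n^{-1/2}$. In both cases \eqref{AT} implies
\begin{equation}\label{AT2}
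A_T[v_m]\lesssim d_T\,(\Theta_n/\Theta_m)^{1/2},\qquad1\le m\le n-1.
\end{equation}

\noindent\emph{The inductive step.} Since $v-v_{n-1}=\sum_{m\le n-2}v^{(m)}$, we have $\Pi_nf(v)=\Pi_nF$ with
\[
F=f(v)-f(v-v_{n-1})+\sum_{\substack{0\le m_1,m_2,m_3\le n-2\\ m_1+m_2+m_3\ge n-6}}v^{(m_1)}\overline{v^{(m_2)}}v^{(m_3)}.
\]
By $(i)$ and \eqref{sup}, $|f(v)-f(v-v_{n-1})|\lesssim\eta^{2/25}\sigma^2|v_{n-1}|$. In estimating the sum we may assume $m_1\ge m_2\ge m_3$, so that $m_1\ge1$. If $x\ge y\ge0$, then $(x+y)^\gamma\le x^\gamma+(2^\gamma-1)y^\gamma$ by concavity, and $2^\gamma-1<0.47$. Using this twice,
\[
(\Theta_n/\Theta_{m_1})^{1/2}\lesssim(\Theta_{m_2}\Theta_{m_3})^{0.235}.
\]
We apply \eqref{AT2} to $v_{n-1}$ and to $v^{(m_1)}=v_{m_1}-v_{m_1+1}$, and \eqref{sup} to the other two factors. For given $m_2,m_3$ there are at most $m_2+m_3+5$ values of $m_1$. Since $6/25=0.24$ and $\Theta_n\lesssim\Theta_{n-1}$, we obtain
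\begin{equation}\label{source}
\begin{aligned}
\int_0^\infty\|F(r')\|_{\max(T,r'),\tau}\,r'dr'
&\lesssim\eta^{2/25}d_T\Big(1+\sum_{m_2,m_3\geq0}\frac{m_2+m_3+5}{(\Theta_{m_2}\Theta_{m_3})^{0.005}}\Big)\\
&\lesssim\eta^{2/25}d_T.
\end{aligned}
\end{equation}
By the formula for $g$ in \eqref{kernel}, the symbol $\mu(\omega)=\pi_n(\omega)q(\omega/L^2)g(\omega,r,r')$ satisfies
\[
|\mu|\le\min(r,1),\qquad|\mu'|\lesssim\max(1,r,r')\min(r,1).
\]
Let $r\le T$. We insert \eqref{kernel} into \eqref{veq}, and apply \eqref{mult} with $\max(T,r')$ in place of $T$. With \eqref{source}, this gives $\jb r\|v_n(r)\|_{T,\tau}\le C\eta^{2/25}d_T$. For small $\eta$, both \eqref{ind1} and \eqref{ind2} follow.
\end{proof}

\section{Nonlinear Profile Decomposition: General Data}\label{secgeneral}

In this section constants may depend on $s$, and all frequencies are dyadic. Put $\beta_N=\max(N^{-1},L^{s-1}N^{-s})$. Then
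\begin{equation}\label{beta}
\sum_{N'>N/16}\beta_{N'}\lesssim\beta_N,\qquad \sum_{N\ge K}N^{1/2}\beta_N\lesssim K^{-1/2}\quad(K\le L).
\end{equation}
Write $z^y(t,x)=z(t,x+y)$. Given the solution $u$ and a time interval $I$, we use the norms
\[
\|z\|_{\mathcal S}=\|z\|_{L^\infty_IL^2_x}+\|z\|_{L^{10/3}(I\times\R^3)},\qquad
\|z\|_{\mathcal B}=\sup_{y\in\R^3}\|u^yz\|_{L^2(I\times\R^3)}.
\]
Both are invariant under spatial translations. If $h$ is the spatial convolution of $u$ with a measure of total variation $O(1)$, then $\|hz\|_{L^2_{t,x}}\lesssim\|z\|_{\mathcal B}$. By interpolation and Bernstein's inequality, $\|P_Nz\|_{L^5_{t,x}}\lesssim N^{1/2}\|P_Nz\|_{\mathcal S}$. Finally, $P_Nf(u)=P_NF_N$ with $F_N=f(u)-f(u_{\le N/16})$, and
\begin{equation}\label{FN}
\|F_N\|_{L^{10/7}_{t,x}}\lesssim\|u\|_{L^5_{t,x}}^2\|u_{>N/16}\|_{\mathcal S},\qquad
\sup_y\|F_Nz^y\|_{L^1_{t,x}}\lesssim\|u_{>N/16}\|_{\mathcal B}\|z\|_{\mathcal B}.
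\end{equation}

\begin{proof}[Proof of Theorem \ref{general}]
The profile is now $U=u_{\le L}$. By continuity and time reversal, it suffices to assume that
\begin{equation}\label{boot2}
\mathcal E[u_{\le L}(t)]\le1,\qquad\|u_N(t)\|_{L^2}\le\beta_N\quad(N>L)
\end{equation}
on an interval $[0,T]$, to improve these bounds by the factor $3/4$, and to prove the other estimates on $[0,T]$ uniformly in $T$. From \eqref{boot2} we get $\|u_N(t)\|_{L^2}\lesssim\beta_N$ for all $N$. For $H\le L$ we also get
\begin{equation}\label{fixed}
\mathcal E[u_{\le H}(t)]\lesssim1,\qquad\|u_{\le H}(t)\|_{L^\infty}\lesssim H^{1/2},\qquad\|u_{>H}(t)\|_{L^3}\lesssim H^{-1/2}.
\end{equation}

For $1\le H\le L$, let $v=u_{\le H}$, $D=f(v)-P_{\le H}f(u)$ and $e=\frac12|\nabla v|^2+\frac14|v|^4$. Then
\begin{equation}\label{localenergy}
\partial_tv=i(\Delta v-f(v)+D),\qquad
\partial_te=\nabla\cdot\Re(\overline{\partial_tv}\,\nabla v)+\Re(\overline{\partial_tv}\,D).
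\end{equation}
The following lemma, proved at the end of the section, controls the terms containing $D$.

\begin{lemma}\label{commutator}
Let $I\subset[0,T]$. There is a function $d(t)\ge0$ with $\int_Id(t)dt\lesssim H^2\|u_{>H/256}\|_{\mathcal B}^2$ such that
\[
\Big|\int\Psi\,\overline{\partial_tv}\,D\,dx\Big|+H\Big|\int\Psi\,\overline{\nabla v}\,D\,dx\Big|\le d(t)\|\Psi\|_{L^\infty}
\]
for every bounded $\Psi(x)$ with Fourier support in $|\xi|\le H/100$.
\end{lemma}

We say that $\mathcal H(K,\Theta)$ holds if, on every interval $I\subset[0,T]$ with $\|u\|^4_{L^4(I\times\R^3)}\le\Theta$,
\begin{equation}\label{HK}
\|u_N\|_{\mathcal S}\le C_0\beta_N,\qquad\|u_N\|_{\mathcal B}\le K^{-1/3}\beta_N\qquad\text{for all }N\ge K.
\end{equation}
Here $C_0$ is a large constant depending only on $s$.

\smallskip
\noindent\textbf{Step 1.} For every $K_0$ there is $\Theta_0\in(0,1)$ such that $\mathcal H(K_0,\Theta_0)$ holds for all large $L$. Indeed, $y_*=\sup_N\beta_N^{-1}\|u_N\|_{\mathcal S}$ is finite by Theorem \ref{H1}. By \eqref{beta}, \eqref{FN} and \eqref{fixed},
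\[
y_*\lesssim1+\|u\|_{L^5_{t,x}}^2y_*,\qquad
\|u\|_{L^5_{t,x}}\lesssim(N_1^{1/2}\Theta_0)^{1/5}+N_1^{-1/2}y_*\quad(N_1\le L).
\]
Take $N_1$ large and then $\Theta_0$ small. A continuity argument in the length of $I$ gives $y_*\le C_0$, and makes $\|u\|_{L^5_{t,x}}$ as small as we wish. Since $\|u_N\|_{\mathcal B}\le\|u\|_{L^5_{t,x}}\|u_N\|_{\mathcal S}$, the assertion follows.

\smallskip
\noindent\textbf{Step 2.} In this step and the next, we find dyadic constants $A\geq256$ and $K_0$ such that
\begin{equation}\label{step}
\mathcal H(K,\Theta)\ \Longrightarrow\ \mathcal H(AK,n\Theta),\qquad n=\lfloor K^{1/10}\rfloor,
\end{equation}
whenever $K_0\le K\le L/256$ and $\Theta\le\exp(\log^2K)$.

Let $\|u\|^4_{L^4(I\times\R^3)}\le n\Theta$. Cutting $I$ into $n$ pieces, we see that \eqref{HK} holds on $I$ with an extra factor $n$. Take $H=256K$ in Lemma \ref{commutator}. Then $\int_Id(t)dt\lesssim n^2K^{-2/3}\le1$. We claim that if $N\ge AK$ and $z$ has spatial Fourier support in $N/2\le|\xi|\le2N$, then
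\begin{equation}\label{bilinear}
\|z\|_{\mathcal B}\lesssim K^{-2/5}[z],\qquad\text{where}\quad
[z]^2=\|z\|_{\mathcal S}^2+\sup_y\|z^y(i\partial_t+\Delta)z\|_{L^1_{t,x}}.
\end{equation}
Using multipliers with integrable kernels, we split $z$ into six pieces, each with Fourier support in a half-space $\pm\xi_j\ge N/4$. This increases $[z]$ by at most a constant factor. By symmetry, we may assume that $\xi_1\ge N/4$ on the Fourier support of $z$.

Fix a real function $\vartheta$ on $\R$ with Fourier support in $[-\frac1{200},\frac1{200}]$, with $\vartheta(\ell)\sim\jb\ell^{-2}$ and $\int\vartheta^2=1$. A multiple of a dilate of $(\sin\ell/\ell)^2*1_{[-1,1]}$ will do. Define
\[
p(t,\ell)=\int H\vartheta^2\big(H(\ell-x_1)\big)e(t,x)dx,\qquad
\Gamma(t,\ell)=\int_{-\infty}^\ell p(t,\ell')d\ell'.
\]
Then $0\le\Gamma\lesssim1$. With $k_H(x)=H^3\jb{Hx}^{-10}$, we have $|\Delta v|^2\lesssim H^2k_H*|\nabla v|^2$. Convolution with $k_H$ increases the weight $\vartheta^2(H(\ell-x_1))$ by at most a constant factor. Also $|f(v)||\nabla v|\lesssim H^{1/2}e$ by \eqref{fixed}. Hence \eqref{localenergy} and Lemma \ref{commutator} give
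\begin{equation}\label{slow}
|\partial_t\Gamma(t,\ell)|\lesssim Hp(t,\ell)+d(t).
\end{equation}

Fix $\ell\in\R$. With $\Gamma$ and $p$ evaluated at $(t,x_1+\ell)$,
\[
\frac d{dt}\int\Gamma|z|^2dx=\int\partial_t\Gamma\,|z|^2dx+2\int p\,\Im(\bar z\partial_1z)dx+2\Im\int\Gamma\,\bar z\,(i\partial_t+\Delta)z\,dx.
\]
For every $\ell'$, the function $\vartheta(H(x_1-\ell'))z$ has Fourier support in $\xi_1\ge N/8$. Since $p$ is a positive superposition of the weights $\vartheta^2(H(x_1-\ell'))$, Plancherel's theorem gives
\[
\int p\,\Im(\bar z\partial_1z)dx\ge\frac N8\int p|z|^2dx.
\]
We fix $A$ so large that this absorbs the term $Hp$ in \eqref{slow}. Integrating over $I$, we get
\begin{equation}\label{plane}
\sup_\ell\int_I\int p(t,x_1+\ell)|z|^2dxdt\lesssim N^{-1}[z]^2.
\end{equation}

If $N'\le H/2$, then $u_{N'}=P_{N'}v$, and so
\begin{align*}
|u_{N'}(t,x)|^2&\lesssim(N')^{-2}k_{N'}*|\nabla v|^2
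\lesssim\int N'\jb{N'(x_1-x_1')}^{-2}e(t,x')dx'\\
&\lesssim\int N'\jb{N'\ell}^{-2}p(t,x_1+\ell)d\ell.
\end{align*}
Thus \eqref{plane} implies $\sup_y\|u_{N'}^yz\|_{L^2_{t,x}}\lesssim K^{-1/2}[z]$. We use this for the $O(\log^2K)$ frequencies $\nu<N'\le H/2$, where $\nu\sim\exp(-3\log^2K)$. The rest of $u$ is small in $L^5_{t,x}$:
\[
\|u_{\le\nu}\|_{L^5_{t,x}}\lesssim(\nu^{1/2}n\Theta)^{1/5}\lesssim K^{-1/2},\qquad
\|u_{>H/2}\|_{L^5_{t,x}}\lesssim nK^{-1/2}\leq K^{-2/5}.
\]
H\"older's inequality completes the proof of \eqref{bilinear}.

\smallskip
\noindent\textbf{Step 3.} Let $I=[t_0,t_1]$ and $N\ge AK$. Let $\psi$ have norm one in $L^1_IL^2_x$ or in $L^{10/7}(I\times\R^3)$, and set $z(t)=P_N\int_t^{t_1}e^{i(t-t')\Delta}\psi(t')dt'$. Then $[z]\lesssim1$. By \eqref{FN} and \eqref{bilinear},
\[
\|F_Nz\|_{L^1_{t,x}}\lesssim nK^{-1/3}\beta_N\,K^{-2/5}.
\]
If $K_0$ is large, Duhamel's formula and duality give
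\begin{equation}\label{free}
\|u_N-e^{i(t-t_0)\Delta}u_N(t_0)\|_{\mathcal S}\le K^{-1/2}\beta_N.
\end{equation}
The free wave here has norm $O(\beta_N)$, with a constant independent of $C_0$. Hence $\|u_N\|_{\mathcal S}\le C_0\beta_N$. By \eqref{FN} again, $[u_N]\lesssim(1+nK^{-1/3})\beta_N\lesssim\beta_N$. So \eqref{bilinear} gives
\[
\|u_N\|_{\mathcal B}\le CK^{-2/5}\beta_N\le(AK)^{-1/3}\beta_N
\]
for large $K_0$. This proves \eqref{step}.

\smallskip
\noindent\textbf{Step 4.} Let $K_j=A^jK_0$ and $\Theta_{j+1}=\lfloor K_j^{1/10}\rfloor\Theta_j$. By induction, $\Theta_j\le\exp(\log^2K_j)$. Let $J$ be the largest index with $K_J\le L/256$. Then $\mathcal H(K_J,\Theta_J)$ holds, and $\Theta_J\ge\exp(c_1\log^2L)$ for some $c_1>0$ and all large $L$. On the other hand, \eqref{morawetz}, \eqref{hypG} and \eqref{boot2} give
\[
\|u\|^4_{L^4([0,T]\times\R^3)}\lesssim\exp(4c_0\log^2L).
\]
With $c_0=c_1/5$, we may therefore take $I=[0,T]$ in the last application of \eqref{step}.

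It follows that $\|u_{>L/256}\|_{\mathcal B}\lesssim L^{-4/3}$. By \eqref{localenergy} and Lemma \ref{commutator} with $H=L$ and $\Psi=1$,
\[
\mathcal E[u_{\le L}(t)]\le\tfrac12+CL^{-2/3}.
\]
By \eqref{free}, $\|u_N(t)\|_{L^2}\le(\frac12+CL^{-1/2})\beta_N$ for $N>L$. Both bounds in \eqref{boot2} are thus improved. Since $\rho=\sum_{N>L}(u_N-e^{it\Delta}P_Nu_0)$, the estimate for $\rho$ follows from \eqref{free} and \eqref{beta}. Finally, $\|u_{>L}\|_{L^5_{t,x}}\lesssim1$ and $\|u_{\le L}\|_{L^5_{t,x}}^5\lesssim L^{1/2}\Theta_J$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{commutator}]
Let $h=u_{>H/256}$, $a=u-h$, $c=u_{>H/8}$ and $b=h-c$. Both $b$ and $c$ are convolutions of $h$ with measures of total variation $O(1)$. Expand the cubic expression $D$ according to $u=a+b+c$. The terms without $c$ add up to zero, because $P_{\le H}$ fixes both $a+b$ and $f(a+b)$. So $D=D_1+D_2$, where $D_1$ collects the terms with one $c$ and two $a$'s, and each term of $D_2$ has at least two factors from $\{b,c\}$.

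Let $Z$ be one of the functions $\partial_tv$ and $H\partial_jv$, $j=1,2,3$, and let $Z'=P_{>H/32}Z$. The Fourier support of $D_1$ lies in $|\xi|\ge H/10$, so $\int\Psi\bar ZD_1=\int\Psi\overline{Z'}D_1$. We may therefore take
\[
d(t)=\sum_Z\int\big(|Z'||D_1|+|Z||D_2|\big)dx.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{dint}
\int_Id(t)dt\lesssim\|h\|_{\mathcal B}\sum_Z\Big(\|Z'\|_{\mathcal B}+\sup_y\|Zh^y\|_{L^2_{t,x}}\Big).
\end{equation}

Recall that $\partial_tv=i\Delta v-iP_{\le H}f(u)$. We have $|a|^2\lesssim H$ and $P_{>H/32}f(a)=0$. With $\zeta=k_H*|h|^3$, this gives
\[
|Z|\lesssim H^2k_H*(|u|+|a|)+\zeta,\qquad|Z'|\lesssim H^2k_H*|h|+\zeta.
\]
By \eqref{fixed}, $\||h|^3\|_{L^2_tL^{6/5}_x}\le\|h\|_{L^\infty_tL^3_x}\|h^2\|_{L^2_{t,x}}\lesssim H^{-1/2}\|h\|_{\mathcal B}$. Young's inequality then yields
\[
\|\zeta\|_{\mathcal B}\le\|a\|_{L^\infty_{t,x}}\|\zeta\|_{L^2_{t,x}}+\|h\|_{L^\infty_tL^3_x}\|\zeta\|_{L^2_tL^6_x}\lesssim H\|h\|_{\mathcal B}.
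\]
Hence the sum in \eqref{dint} is $O(H^2\|h\|_{\mathcal B})$, as required.
\end{proof}

\section{Scattering}\label{secscat}

\begin{proof}[Proof of Theorem \ref{main}]
It is enough to find $L\geq L_0$ and a dilation \eqref{scaling} after which $u_0$ satisfies \eqref{hypR} in case $(i)$, or \eqref{hypG} in case $(ii)$. Indeed, the data $P_{\le n}u_0\in H^1$ then satisfy the same conditions for all $n\ge2L$. By Theorem \ref{radial} or Theorem \ref{general}, their solutions are bounded in $L^5(\R\times\R^3)$ uniformly in $n$. By Theorem \ref{local}, $u$ obeys the same bound on its maximal interval, so it is global and scatters in $H^s$.

Consider case $(i)$, and fix $\eps$ as in Theorem \ref{radial}. For $N=2^j$, $j\geq1$, let
\[
a_N=\int\min\Big(\frac{|\xi|}N,\Big(\frac N{|\xi|}\Big)^{1/3}\Big)|\xi|\,|\mathcal Fu_0(\xi)|^2d\xi.
\]
Then $\sum_Na_N\lesssim\|u_0\|_{\dot H^{1/2}}^2$. Since $\sum_N1/\log N$ diverges, there are arbitrarily large $N$ with $a_N\le1/\log N$. For such $N$, set
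\[
L=(\log N)^{12/13},\qquad\lambda=L/N,\qquad\phi(x)=\lambda u_0(\lambda x).
\]
We use the inequality
\begin{equation}\label{GN}
\|h\|_{L^4}^4\lesssim\|h\|_{\dot H^{1/2}}^2\|\nabla h\|_{L^2}^2.
\end{equation}
With constants depending on $\|u_0\|_{H^{1/2}}$, it gives
\[
\mathcal E[P_{\le L}\phi]+L^{4/3}\|P_{>L}\phi\|_{\dot H^{1/3}}^2\lesssim La_N\le L^{-1/12}.
\]
Moreover, $\|\phi\|_{L^2}\lesssim N^{1/2}\le\exp(L^{13/12})$, and $\|P_{>L}\phi\|_{\dot H^{1/2}}=\|P_{>N}u_0\|_{\dot H^{1/2}}\to0$ as $N\to\infty$. Since $1/12>1/15$ and $13/12<11/10$, the function $\phi$ satisfies \eqref{hypR} once $N$ is large.

In case $(ii)$ it suffices to bound the $L^5_{t,x}$ norm, so we may assume $s<1$. Take $\lambda=cL^{-(1-s)/(s-1/2)}$ and define $\phi$ as before. Then
\[
\|\phi\|_{\dot H^s}=c^{s-1/2}L^{s-1}\|u_0\|_{\dot H^s}.
\]
By \eqref{GN}, the last two conditions in \eqref{hypG} hold if $c$ is small in terms of $s$ and $\|u_0\|_{H^s}$. The norm $\|\phi\|_{L^2}=\lambda^{-1/2}\|u_0\|_{L^2}$ grows only like a power of $L$. So the first condition holds when $L$ is large in terms of the same two quantities.
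\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} H. Bahouri and P. G\'erard, \emph{High frequency approximation of solutions to critical nonlinear wave equations}, Amer. J. Math. \textbf{121} (1999).

\bibitem{B} J. Bourgain, \emph{Scattering in the energy space and below for 3D NLS}, J. Anal. Math. \textbf{75} (1998).

\bibitem{C} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes \textbf{10}, Amer. Math. Soc., 2003.

\bibitem{CW} T. Cazenave and F. Weissler, \emph{The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$}, Nonlinear Anal. \textbf{14} (1990).

\bibitem{CCT} M. Christ, J. Colliander and T. Tao, \emph{Ill-posedness for nonlinear Schr\"odinger and wave equations}, arXiv:math/0311048.

\bibitem{CKSTT1} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Almost conservation laws and global rough solutions to a nonlinear Schr\"odinger equation}, Math. Res. Lett. \textbf{9} (2002).

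\bibitem{CKSTT2} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. \textbf{57} (2004).

\bibitem{D1} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, cubic nonlinear Schr\"odinger equation when $n=3$ via a linear-nonlinear decomposition}, Discrete Contin. Dyn. Syst. \textbf{33} (2013).

\bibitem{D2} B. Dodson, \emph{Global well-posedness and scattering for nonlinear Schr\"odinger equations with algebraic nonlinearity when $d=2,3$ and $u_0$ is radial}, Camb. J. Math. \textbf{7} (2019).

\bibitem{D3} B. Dodson, \emph{Global well-posedness and scattering for the radial, defocusing, cubic nonlinear wave equation}, Duke Math. J. \textbf{170} (2021).

\bibitem{D4} B. Dodson, \emph{Scattering for the defocusing, nonlinear Schr\"odinger equation with initial data in a critical space}, Int. Math. Res. Not. (2023).

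\bibitem{FP} L. G. Farah and B. Pigott, \emph{Nonlinear profile decomposition and the concentration phenomenon for supercritical generalized KdV equations}, arXiv:1610.06904.

\bibitem{GV} J. Ginibre and G. Velo, \emph{Scattering theory in the energy space for a class of nonlinear Schr\"odinger equations}, J. Math. Pures Appl. \textbf{64} (1985).

\bibitem{IT} M. Ifrim and D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, Forum Math. Pi \textbf{11} (2023).

\bibitem{Ka} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. \textbf{162} (1966).

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998).

\bibitem{KM} C. Kenig and F. Merle, \emph{Scattering for $\dot H^{1/2}$ bounded solutions to the cubic, defocusing NLS in 3 dimensions}, Trans. Amer. Math. Soc. \textbf{362} (2010).

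\bibitem{Ke} S. Keraani, \emph{On the blow up phenomenon of the critical nonlinear Schr\"odinger equation}, J. Funct. Anal. \textbf{235} (2006).

\bibitem{LS} J.-E. Lin and W. Strauss, \emph{Decay and scattering of solutions of a nonlinear Schr\"odinger equation}, J. Funct. Anal. \textbf{30} (1978).

\bibitem{MV} F. Merle and L. Vega, \emph{Compactness at blow-up time for $L^2$ solutions of the critical nonlinear Schr\"odinger equation in 2D}, Int. Math. Res. Not. (1998).

\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem{Su} Q. Su, \emph{Global well-posedness and scattering for defocusing, cubic NLS in $\R^3$}, Math. Res. Lett. \textbf{19} (2012).

\bibitem{T} T. Tao, \emph{Nonlinear dispersive equations: local and global analysis}, CBMS Regional Conference Series \textbf{106}, Amer. Math. Soc., 2006.

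\end{thebibliography}

\end{document}
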